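\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\fp}{\mathfrak p}
\newcommand{\df}{\operatorname{def}}
\newcommand{\Cdim}{\operatorname{Confdim}}
\title{Finitely summable Fredholm modules over\\ group von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

This note treats the degree of summability of Fredholm modules as an invariant of an operator algebra, with no preferred dense subalgebra. Let us first describe the problem and its history.

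Connes' character formula \cite{Co1} applies to a Fredholm module $(\cH,F)$ when the commutators $[F,a]$ lie in a Schatten ideal $\ell^p(\cH)$ for all $a$ in some dense subalgebra. For a reduced group $C^*$-algebra the usual choice is the group ring. Nontrivial modules which are summable over $\C\Gamma$ exist for free groups \cite{Co1} and for hyperbolic groups \cite{EN,CP}, and in \cite{EN} their degree is controlled by the dimension of the boundary. Puschnigg \cite{Pu} proved that there are none for higher rank lattices. He observed that $g\mapsto gFg^{-1}-F$ is a cocycle with values in $\ell^p(\cH)$, and extended the fixed point theorem of \cite{BFGM} to Schatten ideals.

This argument needs the group elements to have summable commutators. Other dense subalgebras, for instance the group ring of a second group with the same operator algebra, need not contain any of them. Goffeng and Mesland \cite{GM} stress the difference between fixing the subalgebra and leaving it free. They ask for obstructions to finite summability of bounded modules which resemble Connes' tracial obstruction \cite{Co2} for unbounded ones.

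We obtain such an obstruction for \emph{normal} modules, that is, modules whose representation is contained in a multiple of the regular one. Every $K$-homology class of $C^*_{red}(\Gamma)$ has a normal representative. The obstruction depends only on the group von Neumann algebra $W^*(\Gamma)$. It leads to an isomorphism invariant $\fp(M)\in[2,\infty]$ of ${\rm II}_1$ factors: the infimal degree of summability of a nondegenerate normal module over a weakly dense subalgebra (see 2.2).

\begin{theorem}
\begin{itemize}
\item[i)] Let $\Gamma$ be a higher rank lattice. A normal Fredholm module over $C^*_{red}(\Gamma)$ which is finitely summable over any dense subalgebra whatsoever is a compact perturbation of a degenerate module. If $W^*(\Gamma)$ is a factor, then $\fp(W^*(\Gamma))=\infty$.
\item[ii)] Let $\Gamma$ be a random group on $m$ generators in the triangular model, at density $d\in(\frac13,\frac12)$. With probability tending to one,
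$$C^{-1}\log m\ \le\ \fp(W^*(\Gamma))\ \le\ \Cdim(\partial\Gamma)\ \le\ C\log m ,$$
where $C$ depends only on $d$.
\end{itemize}
\end{theorem}

Thus the factor of such a random group determines the conformal dimension of its boundary up to a bounded ratio. For the group itself, lower bounds on the conformal dimension are due to Dru\c tu and Mackay \cite{DM} and to de Laat and de la Salle \cite{LS1}; the order $\log m$ was reached by Oppenheim \cite{Op}. Earlier numerical invariants of group factors are the Cowling--Haagerup constant \cite{CH} and Vergara's constant \cite{Ve}, both defined by linear approximation or representation theory. Two limitations should be noted. We make no claim about modules which are not normal, and in ii) we do not find the exact value of $\fp$.

For $p=2$ the commutator with $F$ is a closable derivation into a Hilbert bimodule. It generates a completely positive semigroup, to which property (T) applies; this is Peterson's $L^2$-rigidity \cite{Pe}. No such argument can work for all $p$, since hyperbolic Kazhdan groups do have summable modules. Our substitute is an automatic regularity theorem (3.5), valid for every Kazhdan group. It says that such a group, sitting in a finite von Neumann algebra, is approximable \emph{at a polynomial rate} by the elements of any given smooth subalgebra, after a small change of position. If the smooth elements form a von Neumann subalgebra, this is the averaging argument of Christensen \cite{Ch} and Popa \cite{Po}. The local rigidity of cocycles \cite[5.6]{Fu} is a commutative relative. In general there is no conditional expectation to average, and we use instead a family of least squares distances which are almost Hilbertian. The polynomial rate places Puschnigg's cocycle in a uniformly convex interpolation space, where fixed point theorems are available.

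Section 2 contains the definitions and section 3 the precise statements. Section 4 lists the results which we quote, and section 5 gives the proofs.

\section{The setup}

\subsection{Normal Fredholm modules}

Let $M$ be a von Neumann algebra with a faithful normal tracial state $\tau$. For rectangular matrices over $M$ put $\langle x,y\rangle=\sum\tau(y_{ij}^*x_{ij})$ and $\|x\|_\tau=\langle x,x\rangle^{1/2}$. The Schatten norm is denoted by $\|\cdot\|_p$, and we always take $2\le p<\infty$. Representations are unital.

\begin{definition}
A {\bf normal Fredholm module} $(\cH,F)$ over $M$ consists of a normal representation of $M$ on $\cH$ and a bounded selfadjoint operator $F$ with $F^2-1$ compact, such that $[F,x]$ is compact for a weakly dense set of $x\in M$. It is {\bf $p$-summable} if the involutive algebra $\{x\in M:[F,x]\in\ell^p(\cH)\}$ is weakly dense.
\end{definition}

An even or odd Fredholm module over $C^*_{red}(\Gamma)$ is called normal if its representation extends normally to $W^*(\Gamma)$. We take $F$ selfadjoint here too, which is no restriction. By Voiculescu's theorem every $K$-homology class has a normal representative \cite[Chapter 8]{HR}.

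We need the notion of compactness appropriate to von Neumann algebras, which goes back to Ozawa \cite{Oz}; see also \cite{DKP}. Let $\Omega$ be the set of $\eta\in\cH$ with $\|x\eta\|\le\|x\|_\tau$ for all $x\in M$. It is total in $\cH$ and stable under the unit ball of $M$. The norm
$$\|T\|_\Omega=\sup_{\eta,\eta'\in\Omega}|\langle T\eta,\eta'\rangle|\le\|T\|$$
on ${\mathcal L}(\cH)$ satisfies
\begin{equation}\label{omega}
\|xTy\|_\Omega\le\|x\|\,\|T\|_\Omega\|y\|,\qquad
\|V^*XW\|_\Omega\le\|V\|_\tau\|X\|\,\|W\|_\tau
\end{equation}
for $x,y\in M$, columns $V,W$ over $M$ and bounded operators $X$ of the appropriate size. Let $\cB$ be the closure of ${\mathcal L}(\cH)$ in $\ell^\infty(\Omega\times\Omega)$. Let $\cB_0$ be the closure of the compact operators, or equivalently of $\ell^p(\cH)$. Put $\cK_M=\cB_0\cap{\mathcal L}(\cH)$. These spaces are $M$-bimodules.

\begin{definition}
A normal Fredholm module is {\bf weakly degenerate} if $F\in M'+\cK_M$. The {\bf summability exponent} $\fp(M)$ of a ${\rm II}_1$ factor is the infimum of the $p\ge2$ for which $M$ has a $p$-summable normal Fredholm module that is not weakly degenerate. It is $\infty$ if there is no such $p$.
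\end{definition}

One cannot replace $\cK_M$ by the compact operators. Indeed, choose nonzero orthogonal projections $e_k\in M$ and rank one projections $P_k\le e_k$. Then $F=1-2\sum P_k$ is $2$-summable over any ${\rm II}_1$ factor, for reasons unrelated to its structure.

\subsection{Leibniz norms}

\begin{definition}
A {\bf Leibniz norm} on $M$ is a function $L$ from rectangular matrices over $M$ to $[0,\infty]$ with the following properties.
\begin{itemize}
\item[(L1)] On matrices of each size, $L$ is an ultraweakly lower semicontinuous seminorm. It vanishes on scalar matrices, and $L(y^*)=L(y)$.
\item[(L2)] $L(xy)\le L(x)\|y\|+\|x\|L(y)$.
\item[(L3)] $L(y)^2\le\sum L(y_{ij})^2$ for every decomposition of $y$ into blocks $y_{ij}$.
\item[(L4)] The algebra $\{y\in M:L(y)<\infty\}$ is weakly dense.
\end{itemize}
\end{definition}

A $p$-summable normal module gives the Leibniz norm $L(y)=\|[F,y]\|_p$, where $F$ acts diagonally on powers of $\cH$. Property (L3) follows from the triangle inequality in $\ell^{p/2}$, applied to rows and to columns of blocks.

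A {\bf point} is a finite column $V$ over $M$, of any length, with $\|V\|\le1$. For points $V,W$, a matrix $y$ of the appropriate size and $R>0$ put
\begin{align*}
\df(y;V,W)&=\|yW-V\|_\tau^2+\|y^*V-W\|_\tau^2,\\
D_R(V,W)&=\min\{\df(y;V,W):\ \|y\|\le1,\ L(y)\le R\}.
\end{align*}
The minimum exists by ultraweak compactness. By strict convexity, $yW$ is the same for all minimizers $y$. A homomorphism $u:\Gamma\to{\mathcal U}(M)$ makes $\Gamma$ act on points by $gV=Vu_g^*$, and this action preserves each $D_R$.

\subsection{Triangular presentations}

Consider a presentation $\langle a_1,\dots,a_m\mid\cR\rangle$ whose relators are cyclically reduced of length three and involve every generator. Its link is the multigraph on $S=\{a_i^{\pm1}\}$ with edges $\{r^{-1},s\}$, $\{s^{-1},t\}$, $\{t^{-1},r\}$ for each relator $rst$. Let $\mu$ be the normalized degree measure. It is symmetric, and $\mu(s)\ge1/(6|\cR|)$. Let $A$ be the Markov operator of the link, let $\Pi$ be the mean with respect to $\mu$, and put
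$$\lambda=\|A-\Pi\|_{L^2(S,\mu)},\qquad \nu_s=A(s,\cdot).$$
We regard measures on $S$ as measures on any quotient $\Gamma$ of the presented group. Then
\begin{equation}\label{link}
s\,\nu_{s^{-1}}=\nu_s .
\end{equation}
Indeed, an occurrence of $s$ in a relator $stt'$ gives the neighbour $t$ of $s^{-1}$ and the neighbour $t'^{-1}=st$ of $s$, and occurrences of $s^{-1}$ behave symmetrically.

\section{Results}

A {\bf higher rank lattice} is a lattice in a finite product of groups $\mathbf G_i(k_i)$, where $k_i$ is a local field and $\mathbf G_i$ is connected, almost $k_i$-simple and of $k_i$-rank at least two. In section 5.3 we fix constants $c_K>0$ for $K=1,2,\dots$. We consider infinite groups $\Gamma$ and numbers $2\le p<\infty$ satisfying one of two conditions:
\begin{itemize}
\item[(a)] $\Gamma$ is a higher rank lattice.
\item[(b)] $\Gamma$ is a quotient of a group with a triangular presentation such that, for some $K$, one has $\lambda^K|\cR|\le1$ and $p\le c_K\log(1/\lambda)$.
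\end{itemize}

\begin{theorem}
Assume (a) or (b). Let $(\cH,F)$ be a normal Fredholm module over $C^*_{red}(\Gamma)$ such that $[F,a]\in\ell^p(\cH)$ for a norm dense set of $a$. Then there is a degenerate module $(\cH,F_0)$ with $F-F_0\in\ell^p(\cH)$. In particular, the $K$-homology class of $(\cH,F)$ is zero.
\end{theorem}

\begin{theorem}
Assume (a) or (b). Let $(\cH,F)$ be a $p$-summable normal Fredholm module over $M$. Let $e\in M$ be a projection and $W^*(\Gamma)\subset eMe$ a unital normal embedding. Then $eFe-F_0\in\cK_M$ for some operator $F_0=eF_0e$ commuting with $W^*(\Gamma)$.
\end{theorem}

We write $M^t$ for the amplifications of a ${\rm II}_1$ factor, and $\Cdim$ for the Ahlfors regular conformal dimension. A group is icc if its nontrivial conjugacy classes are infinite.

\begin{theorem}
\begin{itemize}
\item[i)] If $\Gamma$ is an icc higher rank lattice, then $\fp(W^*(\Gamma)^t)=\infty$ for all $t>0$.
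\item[ii)] If $\Gamma$ is an infinite icc hyperbolic group, then $\fp(W^*(\Gamma))\le\max(2,\Cdim(\partial\Gamma))$.
\item[iii)] For $d\in(\frac13,\frac12)$ there is a constant $C$ such that, with probability tending to one as $m\to\infty$, a random triangular group $\Gamma$ of density $d$ on $m$ generators satisfies
$$\inf_{t>0}\fp(W^*(\Gamma)^t)\ge C^{-1}\log m,\qquad
\fp(W^*(\Gamma))\le\Cdim(\partial\Gamma)\le C\log m .$$
\end{itemize}
\end{theorem}

\begin{cor}
Let $\Gamma$ and $C$ be as in 3.3 iii). With probability tending to one, every icc hyperbolic group $\Gamma'$ whose factor is stably isomorphic to $W^*(\Gamma)$ satisfies
$$\Cdim(\partial\Gamma')\ \ge\ C^{-2}\Cdim(\partial\Gamma).$$
\end{cor}

All of this rests on the following regularity theorem.

\begin{theorem}
Let $\Gamma$ be a discrete group with property (T). There are a symmetric probability measure $\mu$ with finite generating support and a constant $\Lambda\ge2$ with the following property. For every $(M,\tau)$, every Leibniz norm on $M$, every homomorphism $u:\Gamma\to{\mathcal U}(M)$ and every $q>0$, there are $R>0$ and points $V_0=1,V_1,V_2,\dots$ such that, for all $k$,
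\begin{equation}\label{reg}
\int D_{\Lambda^kR}(V_k,sV_k)\,d\mu(s)\le4^{-k}q^2,\qquad
D_{\Lambda^{k+1}R}(V_k,V_{k+1})\le\Lambda\,4^{-k}q^2 .
\end{equation}
Moreover, for each $K$ there is $\lambda_K\in(0,\frac12)$ such that the following holds. If $\Gamma$ is a quotient of a triangular presentation with $\lambda^K|\cR|\le1$ and $\lambda\le\lambda_K$, then one can take the degree measure $\mu$ and a constant $\Lambda=\Lambda(K)$.
\end{theorem}

Density of the smooth elements alone gives no rate of approximation. In (\ref{reg}) each halving of the error costs only a fixed factor in smoothness.

\section{The work of de Laat, de la Salle and others}

\subsection{Uniformly convex spaces}

The conjecture of Bader, Furman, Gelander and Monod is now a theorem. It was completed by de Laat and de la Salle, after work of Lafforgue, Liao and Oppenheim.

\begin{theorem}{\rm\cite[Theorem A]{LS2}}
Every affine isometric action of a higher rank lattice on a uniformly convex Banach space has a fixed point.
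\end{theorem}

\begin{theorem}{\rm\cite{CR}}
Let $(X_0,X_1)$ be a compatible couple of Banach spaces with $X_1$ uniformly convex. Then the complex interpolation space $[X_0,X_1]_\theta$ is uniformly convex for $0<\theta<1$.
\end{theorem}

We apply this with $X_1=\ell^p(\cH)$, which is uniformly convex by the Clarkson--McCarthy inequalities. For the standard facts on property (T) we refer to \cite{BHV}.

\subsection{Hyperbolic groups and random groups}

\begin{theorem}{\rm\cite{BP}}
Let $\Gamma$ be a nonelementary hyperbolic group and $p>\Cdim(\partial\Gamma)$. Then there is a real function $f\notin\ell^p(\Gamma)+\mathbb R$ such that $\sum_g|f(sg)-f(g)|^p<\infty$ for all $s\in\Gamma$.
\end{theorem}

A random triangular group of density $d$ on $m$ generators is defined by a uniformly chosen set of $(2m-1)^{3d}$ cyclically reduced relators of length three. In the binomial model, each such word is a relator with probability $\rho$, independently of the others.

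\begin{theorem}
Fix $d\in(\frac13,\frac12)$. For some constant $C$ the following hold with probability tending to one.
\begin{itemize}
\item[i)] {\rm\cite{Zu,Ol}, \cite[Theorem 1.11]{DM}} A random triangular group of density $d$ is torsion free and nonelementary hyperbolic, and $\Cdim(\partial\Gamma)\le C\log m$.
\item[ii)] {\rm\cite[Section 7]{LS1}} In the binomial model with $\rho\asymp m^{3d-3}$, the link is connected and $\lambda\le C(\rho m^2)^{-1/2}$.
\end{itemize}
\end{theorem}

\section{Proofs}

\subsection{Geometry of the distances $D_R$}

Clearly $D_R$ is symmetric, nonincreasing in $R$, and unchanged when the rows of a point are permuted. Multiplying minimizers and using (L2) gives
\begin{equation}\label{tri}
D_{R+R'}(U,W)^{1/2}\le D_R(U,V)^{1/2}+D_{R'}(V,W)^{1/2}.
\end{equation}
We shall often use that
\begin{equation}\label{sym}
\df(y;V,W)=\|(1-Y)\zeta\|_\tau^2\quad\text{for}\quad
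Y=\begin{pmatrix}0&y\\y^*&0\end{pmatrix},\quad \zeta=\begin{pmatrix}V\\W\end{pmatrix}.
\end{equation}

\begin{lemma}
For $0<\delta<1$ there is a constant $C_\delta$ such that every matrix $y$, of any norm, satisfies $\df(y;V,W)\ge(1-\delta)D_R(V,W)$ whenever $R\ge C_\delta L(y)$.
\end{lemma}

\begin{proof}
Choose a smooth odd function $f$ with $f=1$ on $[1,\infty)$ and $t\le f(t)\le\min(1,t+\delta/2)$ on $[0,1]$. Then $|1-f(t)|\le(1+\delta/2)|1-t|$ for all real $t$. The matrix $f(Y)$ is off-diagonal. By (\ref{sym}), its corner $y'$ is a contraction with $(1-\delta)\df(y';V,W)\le\df(y;V,W)$.

The power series and (L2) give
$$L(e^{itY})\le nL(e^{itY/n})\le|t|L(Y)e^{|t|\|Y\|/n}$$
for all $n$, so $L(e^{itY})\le|t|L(Y)$. Since $f(Y)=\int\frac{e^{itY}-1}{it}\widehat{f'}(t)\,dt$, we get $L(y')\le L(f(Y))\le\sqrt2\,\|\widehat{f'}\|_1L(y)$.
\end{proof}

A {\bf cloud} $\nu$ is a finite family of points $V_i$ with weights $\nu_i>0$ of sum one. Let $\Xi_\nu$ be the column $(\nu_i^{1/2}V_i)_i$, which is again a point. For a second cloud $\nu'$ with points $W_j$, put
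$$D_R(\nu,\nu')=\sum_{i,j}\nu_i\nu'_j\,D_R(V_i,W_j).$$
To a family $x=(x_{ij})$ of matrices attach the block matrix $\hat x=((\nu_i\nu'_j)^{1/2}x_{ij})$. Then $\|\hat x\|\le\max\|x_{ij}\|$ by the Cauchy--Schwarz inequality, and $L(\hat x)\le\max L(x_{ij})$ by (L3).

The {\bf barycentre} of $\nu$ at scale $R$ is the point
$$B_\nu=\hat y\,\Xi_\nu,\qquad\text{where $y_{ii'}$ is a minimizer for $D_R(V_i,V_{i'})$.}$$
It does not depend on the choice of minimizers, so its formation commutes with the action of $\Gamma$. The barycentre of a single point is that point.

For squared distances in a Hilbert space, $2D(\nu,\nu')-D(\nu,\nu)-D(\nu',\nu')$ is twice the squared distance between the means. Its positivity is Enflo's generalized roundness inequality \cite{En}. The next result is an approximate version of both facts.

\begin{prop}
For $0<\delta\le\frac15$ there is a constant $\Lambda_\delta\ge1$, depending only on $\delta$, with the following property. Let $\nu,\nu'$ be clouds, let $R>0$ and $R'=\Lambda_\delta R$, and put
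\begin{align*}
\cE(\nu,\nu')={}&(2+5\delta)D_R(\nu,\nu')+D_R(\nu,\nu)+D_R(\nu',\nu')\\
&-2(1-\delta)\big(D_{R'}(\nu,\nu)+D_{R'}(\nu',\nu')\big).
\end{align*}
Then the barycentres at scale $R$ satisfy
$$0\ \le\ D_{R'}(B_\nu,B_{\nu'})\ \le\ 16\,\cE(\nu,\nu').$$
\end{prop}

\begin{proof}
We first choose polynomial approximations of $|s|$ and of ${\rm sign}(s)$. Put $z=1-s^2$ and write $\sqrt{1-z}=1-\sum_{k\ge1}\alpha_kz^k$ and $(1-z)^{-1/2}=\sum_{k\ge0}\beta_kz^k$. Here $\alpha_k\ge0$, $\sum\alpha_k=1$, and $\beta_k$ decreases to $0$. For $n\ge2$ let
$$\varphi(s)=1-\sum_{k\ge1}\alpha_kz^{\min(k,n)},\qquad h(s)=s\sum_{k<n}\beta_kz^k .$$
On $[-1,1]$ we have $z\le2(1-s)$ and $|s|-\varphi(s)\le z^2\sum_{k>n}\alpha_k$. On $[0,1]$ we have $0\le s(1-h(s))\le\beta_nz$. Hence, for $n$ large in terms of $\delta$, the following hold on $[-1,1]$:
\begin{align}
&0\le\varphi(s)\le|s|,&& |s|-\varphi(s)\le\delta(1-s)^2,\label{phi}\\
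&|h(s)|\le1,&& s^2(1-h(s))^2\le2(|s|-s)+\delta(1-s)^2.\label{h}
\end{align}

Let $t_{ij}$ be a minimizer for $D_R(V_i,W_j)$ and put $T=\hat t$. Let $Y$ be the selfadjoint contraction attached to $T$ as in (\ref{sym}), and let $\zeta$ be the column $(\Xi_\nu,\Xi_{\nu'})$. Let $\Delta$ be the block diagonal matrix whose blocks are all the $V_i$ and $W_j$. Write $D=D_R(\nu,\nu')$. Expanding the squares and using convexity, we find
\begin{equation}\label{cross}
D=\|Y\Delta\|_\tau^2+\|\zeta\|_\tau^2-2\langle Y\zeta,\zeta\rangle,\qquad \|(1-Y)\zeta\|_\tau^2\le D.
\end{equation}

The polynomial $\varphi$ is even and has no constant term. Therefore $\varphi(Y)={\rm diag}(\hat x,\hat x')$ for families $x=(x_{ii'})$ and $x'=(x'_{jj'})$. Each of their entries is a linear combination, with the coefficients of $\varphi$, of averages of products of the $t_{ij}$ and $t_{ij}^*$. So each entry has Leibniz norm at most $R$ times a constant depending on $\delta$.

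Let $Q=\sum\nu_i\nu_{i'}\df(x_{ii'};V_i,V_{i'})$, and define $Q'$ in the same way from $x'$. The expansion which gave (\ref{cross}) now gives
$$Q+Q'=2\|\varphi(Y)\Delta\|_\tau^2+2\|\zeta\|_\tau^2-4\langle\varphi(Y)\zeta,\zeta\rangle .$$
By (\ref{phi}) we have $\|\varphi(Y)\Delta\|_\tau\le\|Y\Delta\|_\tau$ and $\varphi(Y)\ge|Y|-\delta(1-Y)^2$. Together with (\ref{cross}) this yields
\begin{equation}\label{round}
Q+Q'+4\langle(|Y|-Y)\zeta,\zeta\rangle\le(2+4\delta)D .
\end{equation}

Next we compare $x_{ii'}$ with the minimizer $y_{ii'}$ for $D_R(V_i,V_{i'})$. Dropping the indices, the parallelogram law gives
$$\tfrac12\|(x-y)V_{i'}\|_\tau^2\le\df(x)+\df(y)-2\df\big(\tfrac{x+y}2\big).$$
If $\Lambda_\delta$ is large enough, then $\df(\frac{x+y}2)\ge(1-\delta)D_{R'}(V_i,V_{i'})$ by 5.1. Averaging over $i,i'$ and using convexity, we obtain
$$\tfrac12\|\hat x\,\Xi_\nu-B_\nu\|_\tau^2\le Q+D_R(\nu,\nu)-2(1-\delta)D_{R'}(\nu,\nu).$$
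The same holds for $\nu'$. Let $\xi$ be the column $(B_\nu,B_{\nu'})$. Adding these two inequalities to (\ref{round}) gives
\begin{equation}\label{key}
\tfrac12\|\varphi(Y)\zeta-\xi\|_\tau^2+4\langle(|Y|-Y)\zeta,\zeta\rangle\le\cE(\nu,\nu')-\delta D .
\end{equation}

Finally, $h$ is odd, so $h(Y)$ is off-diagonal. Its corner is a contraction whose Leibniz norm is at most $R'$, after enlarging $\Lambda_\delta$. By (\ref{sym}), (\ref{phi}), (\ref{h}) and (\ref{cross}),
\begin{align*}
D_{R'}(B_\nu,B_{\nu'})&\le\|(1-h(Y))\xi\|_\tau^2\\
&\le8\|\xi-\varphi(Y)\zeta\|_\tau^2+2\|(1-h(Y))\varphi(Y)\zeta\|_\tau^2\\
&\le8\|\xi-\varphi(Y)\zeta\|_\tau^2+4\langle(|Y|-Y)\zeta,\zeta\rangle+2\delta D .
\end{align*}
By (\ref{key}), this is at most $16\,\cE(\nu,\nu')$.
\end{proof}

The constant $\Lambda_\delta$ does not depend on the sizes of the clouds. This is what will make our estimates uniform over random groups.

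\subsection{Regularity of Kazhdan groups}

Call $\Lambda\ge2$ {\bf admissible} for $(\Gamma,\mu)$ if the following holds for all $M$, $L$ and $u$. Whenever a point $V$ and numbers $R,q>0$ satisfy $\int D_R(V,sV)\,d\mu(s)\le q^2$, there is a point $V'$ with
\begin{equation}\label{step}
\int D_{\Lambda R}(V',sV')\,d\mu(s)\le q^2/4,\qquad D_{\Lambda R}(V,V')\le\Lambda q^2 .
\end{equation}

Given $V$, put $\psi_r(g)=D_r(V,gV)$, so that $D_r(gV,g'V)=\psi_r(g^{-1}g')$. A finitely supported probability measure $\nu$ on $\Gamma$ defines the cloud of the points $gV$ with weights $\nu(g)$. Up to the order of the rows, $B_{s\nu}=sB_\nu$. For a function $\psi$ on $\Gamma$ we write
\begin{align*}
\psi(\nu,\nu')&=\sum\nu(g)\nu'(g')\psi(g^{-1}g'),\\
E_\psi(\nu,\nu')&=2\psi(\nu,\nu')-\psi(\nu,\nu)-\psi(\nu',\nu').
\end{align*}

\begin{prop}
Let $\Gamma$ have property (T). Let $\mu$ be symmetric, with finite generating support and $\mu(1)\ge\frac12$. Then some constant is admissible for $(\Gamma,\mu)$.
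\end{prop}

\begin{proof}
There is $\rho<1$ such that $\|\pi(\mu)\|\le\rho$ for every orthogonal representation $\pi$ without invariant vectors. Fix $n$ with $32\rho^{2n}<\frac14$ and put $\nu=\mu^{*n}$.

Let $\psi$ be conditionally of negative type. By Delorme's theorem $\psi(g)=\|\pi(g)v-v\|^2$, and we may assume that $\pi$ has no invariant vectors. Then $E_\psi(\nu,s\nu)=2\|\pi(s)\pi(\nu)v-\pi(\nu)v\|^2$. The spectral theorem for $\pi(\mu)$ gives
\begin{equation}\label{kazh}
\int E_\psi(\nu,s\nu)\,d\mu(s)\le2\rho^{2n}\int\psi\,d\mu .
\end{equation}

Now let $V,R,q$ be given and let $k\ge5$. By (\ref{tri}),
$$\psi_{kR}(g)\le|g|^2q^2/\min\mu\qquad\text{for word length }|g|\le k,$$
the minimum being taken over the support of $\mu$. The sum $\sum_{|g|\le k}\psi_r(g)$ is nonincreasing in $r$. Apply the pigeonhole principle to the scales $kR\,\Lambda_{1/k}^j$, $j\geq0$. We find $r\ge kR$ and $r'=\Lambda_{1/k}\,r\le N_kR$ such that
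$$0\le\psi_r(g)-\psi_{r'}(g)\le q^2/k\qquad(|g|\le k).$$
Here $N_k\ge k$ depends only on $k$, $\Gamma$ and $\mu$.

Suppose that no $N_k$ is admissible. For each $k$ choose a counterexample, and scales $r,r'$ as above. Along a subsequence, $q^{-2}\psi_r$ and $q^{-2}\psi_{r'}$ converge pointwise to the same symmetric function $\psi$, with $\psi(1)=0$ and $\int\psi\,d\mu\le1$. We apply 5.2 at scale $r$ with $\delta=1/k$. For any two fixed measures, $q^{-2}\cE$ converges to $E_\psi$. Hence $E_\psi\ge0$, which means that $\psi$ is conditionally of negative type.

Put $V'=B_\nu$. By 5.2 and (\ref{kazh}),
$$\limsup_k\ q^{-2}\int D_{r'}(V',sV')\,d\mu(s)\le32\rho^{2n}<\tfrac14 .$$
Also $q^{-2}D_{r'}(V',V)\le16q^{-2}\cE(\nu,\delta_1)$ stays bounded. So (\ref{step}) holds with $\Lambda=N_k$ for large $k$, a contradiction.
\end{proof}

\begin{prop}
For each $K$ there are $\lambda_K\in(0,\frac12)$ and $\Lambda(K)$ such that $\Lambda(K)$ is admissible for every quotient of a triangular presentation with $\lambda^K|\cR|\le1$ and $\lambda\le\lambda_K$, equipped with the degree measure.
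\end{prop}

\begin{proof}
Fix $J$ with $2^J>K$, and let $\delta>0$ be small. Define probability measures on $S\times S$ by $\omega_k(t,t')=\mu(t)A^k(t,t')$ and $\omega_\infty=\mu\otimes\mu$. Put
$$\psi_r[k]=\int\psi_r(t^{-1}t')\,d\omega_k(t,t').$$
Then $\psi_r[0]=0$. Both marginals of $\omega_k$ are $\mu$, so (\ref{tri}) gives $\psi_r[k]\le4q^2$ for $r\ge2R$. By the pigeonhole principle there are $r\ge2R$ and $r'=\Lambda_\delta r$, with $r'/R$ bounded in terms of $J$ and $\delta$, such that
$$\psi_r[k]-\psi_{r'}[k]\le\delta q^2\qquad\text{for }k\le2^J\text{ and }k=\infty.$$
Put $a_k=q^{-2}(\psi_r[\infty]-\psi_r[k])$.

Let $0\le\vartheta\le1$ and $1\le k\le2^{J-1}$. Apply 5.2 at scale $r$ to $\nu=\vartheta\delta_t+(1-\vartheta)\mu$ and $\nu'=A^k(t,\cdot)$, and average over $t$ with respect to $\mu$. The averages of $\nu\otimes\nu$, $\nu\otimes\nu'$ and $\nu'\otimes\nu'$ are
$$\vartheta^2\omega_0+(1-\vartheta^2)\omega_\infty,\qquad
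\vartheta\omega_k+(1-\vartheta)\omega_\infty,\qquad \omega_{2k}.$$
So the average of $E_{\psi_r}(\nu,\nu')$ equals $\vartheta^2\psi_r[\infty]+q^2(a_{2k}-2\vartheta a_k)$. The average of $\cE-E_{\psi_r}$ is at most $20\delta q^2+4(\delta+4\delta)q^2=40\delta q^2$. Therefore
\begin{equation}\label{cs}
0\le q^{-2}\int\cE(\nu,\nu')\,d\mu(t)\le4\vartheta^2-2\vartheta a_k+a_{2k}+40\delta .
\end{equation}
If $a_{2k}+40\delta\le\gamma$ with $0<\gamma\le1$, the choice $\vartheta=\sqrt\gamma/2$ gives $a_k\le2\sqrt\gamma$.

To start this recursion, note that for $k=2^J$
$$|A^k(t,t')/\mu(t')-1|\le\lambda^k/\min\mu\le6|\cR|\lambda^{K+1}\le6\lambda .$$
Thus $\omega_{2^J}\ge(1-6\lambda)\omega_\infty$ and $a_{2^J}\le24\lambda$. After $J-1$ steps we reach $a_2+40\delta\le2^{-8}$, provided that $\delta$ and $\lambda_K$ are small enough in terms of $J$.

Now (\ref{cs}) with $\vartheta=0$ and $k=1$, together with 5.2, gives
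$$\int D_{r'}(B_\mu,B_{\nu_s})\,d\mu(s)\le q^2/16 .$$
By (\ref{link}) and (\ref{tri}),
$$D_{2r'}(B_\mu,sB_\mu)^{1/2}\le D_{r'}(B_\mu,B_{\nu_s})^{1/2}+D_{r'}(B_{\nu_{s^{-1}}},B_\mu)^{1/2}.$$
Since $\mu$ is symmetric, $V'=B_\mu$ satisfies $\int D_{2r'}(V',sV')\,d\mu\le q^2/4$. Finally $D_{r'}(V',V)\le16\,\cE(\mu,\delta_1)\le112\,q^2$. This proves (\ref{step}) with a constant depending only on $K$.
\end{proof}

\begin{proof}[Proof of Theorem 3.5]
We have $\df(y;1,u_s^*)=2\|y-u_s\|_\tau^2$. By (L4) and Kaplansky's density theorem, the point $V_0=1$ satisfies $\int D_R(V_0,sV_0)\,d\mu\le q^2$ for $R$ large. Now iterate (\ref{step}), with the constant given by 5.3 or 5.4.
\end{proof}

\subsection{Rigidity over weakly dense subalgebras}

Choose $c_K>0$ so small that
\begin{equation}\label{ck}
c_K\le\frac2{\log(1/\lambda_K)},\qquad c_K\le\frac2{\log(8\Lambda(K)^3)} .
\end{equation}
Since $p\ge2$, condition (b) then implies $\lambda\le\lambda_K$ and $\lambda^{2/p}\le1/(8\Lambda(K)^3)$. In both cases (a) and (b) the group has property (T); for (b) this is \.Zuk's criterion \cite{Zu}.

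\begin{proof}[Proof of Theorem 3.2]
We may rescale so that $\|F\|\le1$, since the condition on $F^2$ plays no role. Extend the canonical unitaries of $W^*(\Gamma)$ by $1-e$ to get a homomorphism $u:\Gamma\to{\mathcal U}(M)$. Then $g\cdot T=u_gTu_g^*$ defines isometric actions on $\ell^p(\cH)$, $\cB_0$ and $\cB$. Let $L(y)=\|[F,y]\|_p$, and let $S$ be the support of $\mu$.

\medskip
\emph{Step 1: a cocycle with polynomial approximations.} For a point $V$ put $F_V=V^*FV$, so that $F_{gV}=g\cdot F_V$. For any matrix $y$ of the right size,
$$F_V-F_W=V^*[F,y]W+V^*F(V-yW)+(y^*V-W)^*FW .$$
Taking a minimizer for $y$ and using (\ref{omega}), we get
\begin{equation}\label{split}
F_V-F_W=T+Z,\qquad\|T\|_p\le R,\qquad\|Z\|_\Omega\le2D_R(V,W)^{1/2}.
\end{equation}

Fix $q>0$ and take the points $V_k$ of Theorem 3.5. By (\ref{split}), $F_{V_{k+1}}-F_{V_k}=T_k+Z_k$ with $\|T_k\|_p\le\Lambda^{k+1}R$ and $\|Z_k\|_\Omega\le2\sqrt\Lambda\,2^{-k}q$. Put
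$$F'=F+\sum_{k\ge0}Z_k\in\cB,\qquad b(g)=g\cdot F'-F' .$$
Then $\|F'-F\|_\Omega\le4\sqrt\Lambda\,q$, and $F'-F_{V_k}=\sum_{j\ge k}Z_j-\sum_{j<k}T_j$. Apply (\ref{split}) once more, to $sV_k$ and $V_k$. This gives, for every $k$ and every $s\in S$, a decomposition
\begin{equation}\label{hold}
b(s)=b_k'(s)+b_k''(s),\qquad\|b_k'(s)\|_p\le C\Lambda^k,\qquad\|b_k''(s)\|_\Omega\le C2^{-k},
\end{equation}
with $C$ independent of $k$. In particular $b$ takes values in $\cB_0$.

\medskip
\emph{Step 2: there is a $\Gamma$-fixed element in $F'+\cB_0$.} In case (a), choose $0<\theta<1$ with $\Lambda^\theta<2^{1-\theta}$. The space $X=[\cB_0,\ell^p(\cH)]_\theta$ is uniformly convex by 4.2, and $\Gamma$ acts on it isometrically. By (\ref{hold}) and the interpolation inequality,
$$\|b'_{k+1}(s)-b'_k(s)\|_X=O\big((\Lambda^\theta2^{\theta-1})^k\big).$$
So $b_k'(s)$ converges in $X$, and its limit is $b(s)$. Hence $b$ is a cocycle with values in $X$. By 4.1, $b(g)=g\cdot x-x$ for some $x\in X\subset\cB_0$. The element $F'-x$ is fixed.

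In case (b) we average over links, in the spirit of \cite{Zu,LS1,Op}. Put $F^{(n)}=\mu^{*n}\cdot F'$ and $b^{(n)}(s)=s\cdot F^{(n)}-F^{(n)}$. For functions $c:S\to\cB$ define
$$(\Theta c)(s)=((A-\Pi)c)(s)-s\cdot((A-\Pi)c)(s^{-1}).$$
We have $((A-\Pi)b^{(n)})(s)=\nu_s\cdot F^{(n)}-\mu\cdot F^{(n)}$. So (\ref{link}) gives $b^{(n+1)}=\Theta b^{(n)}$.

The norm of $\Theta$ on $L^p(S,\mu;\cB)$ is at most $4$. The operator $A-\Pi$ has norm $\lambda$ on $L^2(S,\mu;\ell^2(\cH))$ and norm at most $2$ on $L^\infty(S,\mu;\cK(\cH))$. By interpolation, the norm of $\Theta$ on $L^p(S,\mu;\ell^p(\cH))$ is at most $4\lambda^{2/p}$. Now (\ref{hold}) with $k=3n$ and (\ref{ck}) give
$$\|b^{(n)}\|_{L^p(S,\mu;\cB)}\le C(4\lambda^{2/p}\Lambda^3)^n+C\,4^n2^{-3n}\le2C\,2^{-n}.$$
Since $F^{(n+1)}-F^{(n)}=\Pi b^{(n)}\in\cB_0$, the sequence $F^{(n)}$ converges to a fixed element of $F'+\cB_0$.

\medskip
\emph{Step 3: letting $q$ tend to zero.} Let $F_0$ be a weak limit point of $g\cdot(eFe)$ as $g\to\infty$ in $\Gamma$. Let $\epsilon>0$. Apply the first two steps with $q$ small and compress by $e$. We obtain a fixed element $F''\in\cB$ and a compact operator $Q=eQe$ with
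$$\|eFe-F''-Q\|_\Omega\le\epsilon .$$
As $g\to\infty$, $u_ge$ tends to zero weakly, and hence so does $g\cdot Q$. Conjugating the last inequality by $u_g$ and passing to the limit gives $\|F_0-F''\|_\Omega\le\epsilon$. Thus $\|eFe-F_0-Q\|_\Omega\le2\epsilon$, and $\|g\cdot F_0-F_0\|_\Omega\le2\epsilon$ for all $g$. Since $F_0$ does not depend on $\epsilon$, the theorem follows.
\end{proof}

\subsection{Modules over lattices and random groups}

\begin{proof}[Proof of Theorem 3.1]
Apply 3.2 with $M=W^*(\Gamma)$ and $e=1$. The operator $F_0$ is a weak limit of conjugates of $F$. It is therefore selfadjoint, and odd in the graded case. It commutes with $\Gamma$, and $T=F-F_0$ lies in $\cK_M$. We show that $T\in\ell^p(\cH)$.

The action of $\Gamma$ on $\ell^2(\cH)=\cH\otimes\overline\cH$ is contained in a multiple of the regular representation, and $\Gamma$ is not amenable. By Kesten's theorem and interpolation, the map $X\mapsto\sum\mu(s)u_sXu_s^*$ has norm less than one on $\ell^p(\cH)$.

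There are unitaries $v_s\in C^*_{red}(\Gamma)$, arbitrarily close to $u_s$ in norm, with $[F,v_s]\in\ell^p(\cH)$. Indeed, approximate $u_s$ by an element $a$ with summable commutator, and expand $v_s=a(a^*a)^{-1/2}$ in powers of $1-a^*a$. We choose them so that $\Phi(X)=\sum\mu(s)v_sXv_s^*$ still has norm less than one on $\ell^p(\cH)$.

Since $[T,v_s]=[F,v_s]$, we have $T-\Phi T\in\ell^p(\cH)$. Put $T_1=\sum_{n\ge0}\Phi^n(T-\Phi T)\in\ell^p(\cH)$. Then $T-T_1\in\cK_M$ is fixed by $\Phi$, and $\Phi$ is a contraction for $\|\cdot\|_\Omega$. For every $X\in\ell^p(\cH)$ and every $n$,
$$\|T-T_1\|_\Omega\le\|T-T_1-X\|_\Omega+\|\Phi^nX\|_p .$$
The right side can be made arbitrarily small, so $T=T_1$.

Finally, $F_0^2-1$ is compact and commutes with the unitaries $u_g$, which tend weakly to zero. So it vanishes, and $(\cH,F_0)$ is degenerate.
\end{proof}

\begin{lemma}
Let $\Gamma$ be icc and assume (a) or (b). Then every $p$-summable normal Fredholm module over $N=W^*(\Gamma)^t$ is weakly degenerate.
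\end{lemma}

\begin{proof}
Write $W^*(\Gamma)=eMe$ with $M=M_n(N)$. Let $G=F\otimes1_n$ be the amplified module, and let $F_0$ be the operator which 3.2 attaches to it. By Kaplansky's theorem and (\ref{omega}), $[G,x]\in\cK_M$ for all $x\in M$. Choose finitely many partial isometries $w_i\in M$ with $w_i^*w_i\le e$ and $\sum w_iw_i^*=1$. Modulo $\cK_M$,
$$G=\sum Gw_iw_i^*\equiv\sum w_i\,eGe\,w_i^*\equiv\sum w_iF_0w_i^* .$$
The last operator commutes with $M$, because $F_0$ commutes with each $w_j^*xw_i$. So it has the form $F_1\otimes1_n$ with $F_1\in N'$. If $\eta$ lies in the set $\Omega$ for $N$, then $n^{-1/2}(\eta,0,\dots,0)$ lies in the set $\Omega$ for $M$. Taking the first diagonal entry therefore gives $F-F_1\in\cK_N$.
\end{proof}

\begin{proof}[Proof of Theorem 3.3]
Part i) follows from 5.5.

For ii), let $p>\max(2,\Cdim(\partial\Gamma))$ and take $f$ as in 4.3. Write $df$ for its differences along the generators. By nonamenability, $\|\phi\|_p\le C\|d\phi\|_p$ for all finitely supported $\phi$. Applying this to ${\rm sign}(\phi)(|\phi|-\epsilon)_+$ extends it to all real $\phi$ vanishing at infinity.

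Suppose that every truncation $f_n=\max(-n,\min(f,n))$ has a limit $l_n$ at infinity. Then $\|f_n-l_n\|_p\le C\|df\|_p$. So the $l_n$ are bounded, and $f\in\ell^p(\Gamma)+\mathbb R$, which is false. After truncating and rescaling, we may therefore assume that $|f|\le\frac12$ and that $f$ has no limit at infinity. The multiplication operator
$$F=\begin{pmatrix}f&\sqrt{1-f^2}\\ \sqrt{1-f^2}&-f\end{pmatrix}\quad\text{on }\ell^2(\Gamma)\oplus\ell^2(\Gamma)$$
defines a normal module which is $p$-summable over $\C\Gamma$. The vectors $\eta_g=(\delta_g,0)=u_g\eta_1$ lie in $\Omega$ and tend weakly to zero. If $F-F_0\in\cK_M$ with $F_0\in M'$, then $f(g)=\langle F\eta_g,\eta_g\rangle$ tends to $\langle F_0\eta_1,\eta_1\rangle$, a contradiction. So the module is not weakly degenerate.

For iii), choose $\rho$ so that the expected number of relators in the binomial model is $\frac12(2m-1)^{3d}$. Conditionally on its size, the binomial set of relators is uniform. With probability tending to one it can thus be completed to a uniform set of $(2m-1)^{3d}$ relators. By 4.4, the random group $\Gamma$ is then an infinite icc hyperbolic group, and it is a quotient of a triangular presentation with
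$$|\cR|\le(2m)^3,\qquad\lambda\le m^{-\kappa},\qquad\kappa=d-\tfrac13 .$$
Take $K\ge4/\kappa$. For large $m$, condition (b) holds for all $2\le p\le c_K\kappa\log m$. The lower bound follows from 5.5. It exceeds $2$ for large $m$, so the upper bounds follow from ii) and 4.4.
\end{proof}

\begin{proof}[Proof of Corollary 3.4]
If $W^*(\Gamma')\simeq W^*(\Gamma)^t$, then 3.3 gives
$$\max(2,\Cdim(\partial\Gamma'))\ge\fp(W^*(\Gamma)^t)\ge C^{-1}\log m\ge C^{-2}\Cdim(\partial\Gamma),$$
and $C^{-1}\log m>2$ for large $m$.
\end{proof}

\end{document}
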